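\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Var}{\mathit{Var}_k}
\newcommand{\Con}{\mathit{Con}}
\newcommand{\Span}{\mathit{Span}}
\newcommand{\bl}{\mathrm{bl}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\K}{\operatorname{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{thm}{Theorem}[section]
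\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}

\begin{document}
\title[Blow-up presentations for the K-theory of varieties]{Blow-up presentations for the higher K-theory of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift Bittner's presentation from the Grothendieck group of varieties to the Grothendieck spectrum. Over an arbitrary field, smooth projective varieties and blow-ups along smooth centers generate a groupoid which has the K-groups of all varieties in every degree $i\ge 2$. This uses no resolution of singularities. In characteristic zero the same holds in all degrees, degree zero being Bittner's theorem. We also obtain the spectrum from a category glued freely out of smooth projective varieties subject to blow-up squares, and we split it off the K-theory of the universal cohomology theory. Assuming only weak resolution, we present the Grothendieck group in positive characteristic in terms of smooth projective varieties.
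\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field. Varieties over $k$ and piecewise isomorphisms form a groupoid $\cG$, which is symmetric monoidal under disjoint union. Its group completion is the \emph{Grothendieck spectrum} $\K(\Var)$ of Zakharevich~\cite{Zak}; see~\cite{KLMMS} for this description. The group $\K_0(\Var)$ is the Grothendieck group of varieties. The higher groups record how varieties are cut up and reassembled.

In characteristic zero Bittner~\cite{Bit} proved that $\K_0(\Var)$ is generated by the smooth projective varieties, subject only to $[\emptyset]=0$ and $[\Bl_YX]-[E]=[X]-[Y]$. Here $Y\subset X$ is a smooth closed subvariety and $E$ is the exceptional divisor. Bergh~\cite{Ber} extended this to Deligne--Mumford stacks. Two restrictions have remained. The first is the characteristic: the proof rests on weak factorization, which Abramovich and Temkin~\cite{AT} obtain in characteristic $p$ under the hypothesis of functorial resolution and principalization. The second is the degree: Campbell, Kuijper, Merling and Zakharevich~\cite[Question~4.14]{CKMZ} ask for a version of the theorem for the whole spectrum, and propose two candidates built by squares K-theory.

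In this note we give such a version, using other constructions. Each blow-up relation is witnessed by a piecewise isomorphism
$$\Bl_YX\sqcup Y\longrightarrow X\sqcup E.$$
These maps and the isomorphisms of smooth projective varieties generate a symmetric monoidal subgroupoid $\cG^{\bl}$ of $\cG$, whose $\K_0$ is Bittner's group. We show that \emph{over every field} the map $\K_i(\cG^{\bl})\to\K_i(\Var)$ is bijective for $i\ge2$ and injective for $i=1$. In characteristic zero it is bijective for all $i$ (Theorem~\ref{main}). The key point is a factorization theorem which needs no resolution: after adding components, every commutator of piecewise automorphisms is a composite of isomorphisms, blow-ups and blow-downs with smooth centers.

The relations in $\cG^{\bl}$ are inherited from $\cG$. We therefore also give a presentation in which nothing is inherited. In characteristic zero, $\K(\Var)$ is the K-theory of the Waldhausen category obtained by gluing smooth projective varieties and declaring blow-up squares to be pushouts (Theorem~\ref{glue}).

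Gillet and Soul\'e~\cite{GS} and Guill\'en and Navarro Aznar~\cite{GN} showed how cohomology theories for smooth projective varieties give Euler characteristics. Kuijper~\cite{Kui} and the authors of~\cite{CKMZ} lifted this to K-theory spectra. We prove that nothing is lost in this way: $\K(\Var)$ is a direct summand of the K-theory of the universal such theory, with the same $\K_0$ (Theorem~\ref{split}). The last two results do not use weak factorization. They hold in characteristic $p$ as soon as Hironaka's theorems hold there, without any functoriality.

Assuming only weak resolution, Annala, Satriano and Sundbo~\cite{ASS} showed that Hodge numbers factor through $\K_0(\Var)$ in characteristic $p$. Under the same assumption we determine all relations between classes of smooth projective varieties: they are the Euler characteristics of exact complexes (Theorem~\ref{complexes}).

One would like Theorem~\ref{main} to hold in all degrees over every perfect field. We do not prove this. In characteristic $p$ we obtain neither bijectivity in degree zero nor surjectivity in degree one without assuming weak factorization. We also make no claim about the two candidates of~\cite{CKMZ}.

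\subsection*{Conventions:}
A \emph{variety} is a reduced separated scheme of finite type over $k$. A \emph{piecewise morphism} is given by morphisms on the strata of a finite stratification, up to refinement. We write $\Con$ for the resulting category, so that $\cG$ is its groupoid of isomorphisms. Constructible subsets are regarded as objects of $\Con$. An \emph{embedding} is a piecewise isomorphism onto a constructible subset. The letter $K$ denotes a finitely generated field extension of $k$.

\section{Resolution and factorization}
We will refer to the following properties of $k$.
\begin{itemize}
\item[(R)] Every integral projective variety admits a birational morphism from a smooth projective variety.
\item[(D)] If $V\to X$ is a birational morphism of integral projective varieties with $X$ smooth, then some composite $X'\to X$ of blow-ups with smooth centers factors through $V$.
\item[(F)] Every birational map of connected smooth projective varieties is a composite of blow-ups and blow-downs of smooth projective varieties with smooth centers.
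\end{itemize}

\begin{thm}
In characteristic zero, \textup{(R)} and \textup{(D)} hold by~\cite{Hir}, and \textup{(F)} holds by~\cite{Wlo} and~\cite{AKMW}.
\end{thm}

\begin{rem}
Perry and Schreieder~\cite{PS} sketch a proof of resolution over perfect fields whose characteristic is large compared with the dimension. They also report an anonymous formal proof of resolution in every positive characteristic. We use neither, and we state our hypotheses wherever they are needed.
\end{rem}

\section{The groupoid generated by blow-ups}
Let $X$ be smooth and projective and let $Y\subset X$ be a smooth closed subvariety. The associated \emph{move} $\Bl_YX\sqcup Y\to X\sqcup E$ identifies $\Bl_YX-E$ with $X-Y$. It sends $E\subset\Bl_YX$ to the summand $E$, and the summand $Y$ to $Y\subset X$.

\begin{defi}
Let $\cG^{\bl}$ be the smallest symmetric monoidal subgroupoid of $\cG$ containing the smooth projective varieties, their isomorphisms and the moves. A piecewise isomorphism $\phi$ between smooth projective varieties is \emph{factorizable} if $\phi\sqcup\id_W$ lies in $\cG^{\bl}$ for some smooth projective $W$.
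\end{defi}

Factorizable maps are closed under composition, inversion, and adding or cancelling identity summands. By construction $\K_0(\cG^{\bl})$ is the group defined by Bittner's generators and relations.

\begin{thm}\label{main}
Let $k$ be any field. The map $\K_i(\cG^{\bl})\to\K_i(\Var)$ is bijective for $i\ge2$ and injective for $i=1$. If \textup{(R)} and \textup{(F)} hold, in particular in characteristic zero, then $\K(\cG^{\bl})\to\K(\Var)$ is an equivalence of spectra.
\end{thm}

\begin{prop}\label{fact}
Over any field, the commutator of two piecewise automorphisms of a smooth projective variety is factorizable. If \textup{(R)} and \textup{(F)} hold, every piecewise isomorphism between smooth projective varieties is factorizable.
\end{prop}

We begin by deducing the theorem from the proposition.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a family of smooth projective varieties in which each isomorphism class occurs infinitely often. For a finite set $J$ of indices let $X_J$ be the disjoint union of the corresponding members. Every variety embeds in a disjoint union of projective spaces, so the $X_J$ are cofinal in $\cG$ as well as in $\cG^{\bl}$. Put
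$$\Gamma=\varinjlim\Aut_{\cG}(X_J),\qquad \Gamma^{\bl}=\varinjlim\Aut_{\cG^{\bl}}(X_J).$$
By the group completion theorem, the commutator subgroups of $\Gamma$ and $\Gamma^{\bl}$ are perfect, and the base components of the two K-theory spaces are the plus constructions $B\Gamma^+$ and $(B\Gamma^{\bl})^+$. (See~\cite[IV.4]{Wei} for a countable cofinal family. The general case follows by a filtered colimit.)

Let $\Gamma'=[\Gamma,\Gamma]$. Proposition~\ref{fact} gives $\Gamma'\subset\Gamma^{\bl}\subset\Gamma$. As $\Gamma'$ is perfect, it is also the commutator subgroup of $\Gamma^{\bl}$. So both plus constructions have universal cover $(B\Gamma')^+$, and the map on fundamental groups is the injection $\Gamma^{\bl}/\Gamma'\to\Gamma/\Gamma'$. This proves the first assertion.

Under (R) and (F) we have $\Gamma^{\bl}=\Gamma$, and only $\K_0$ remains. Surjectivity follows from (R) by induction on the dimension. If smooth projective varieties $X$ and $X'$ have the same class in $\K_0(\Var)$, there is a piecewise isomorphism $X\sqcup V\to X'\sqcup V$. By cofinality we can take $V$ smooth and projective. This map is factorizable, so $[X]=[X']$ in $\K_0(\cG^{\bl})$.
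\end{proof}

It remains to prove Proposition~\ref{fact}. Call two embeddings $\iota:A\to X$ and $\iota':A\to X'$ into smooth projective varieties \emph{equivalent} if $g\iota=\iota'$ for some $g:X\sqcup W\to X'\sqcup W'$ in $\cG^{\bl}$. This is an equivalence relation. The definition of a move shows that the class of an embedding is unchanged if we
\begin{itemize}
\item[(a)] compose it with a closed immersion of smooth projective varieties, or
\item[(b)] lift it to the blow-up along a smooth center disjoint from its image.
\end{itemize}

Let $P_d\to\PP^M$, for $d\ge0$ and $M\ge1$, be the projective completion of the line bundle $\cO(d)$. The section $x_0^d$ identifies the part of $P_d$ over $\A^M=\{x_0\ne0\}$ with $\A^M\times\PP^1$.

\setcounter{step}{0}
\begin{step}\label{equiv}
Any two embeddings of a variety $A$ into smooth projective varieties are equivalent on each stratum of a suitable stratification of $A$.
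\end{step}

\begin{proof}
We use the graph construction familiar from the theory of affine embeddings, as in~\cite{Kal}.

Multiplication by $x_0$ defines a birational map $P_d\dashrightarrow P_{d+1}$ which is the identity on $\A^M\times\PP^1$. It is an elementary transformation: it blows up the section at infinity over $\{x_0=0\}$ and blows down to the zero section over $\{x_0=0\}$. Moreover, $P_1$ is the blow-up of $\PP^{M+1}$ in a point outside $\A^{M+1}$. By (b), an embedding into $\A^M\times\A^1$ therefore has the same class whether we regard it as an embedding into $\PP^{M+1}$ or into any $P_d$.

Let $\iota:A\to\A^M\subset\PP^M$ be an immersion and let $f$ be a polynomial of degree at most $d$. Then $f$ defines a section $\PP^M\to P_d$, so by (a) the embeddings $\iota$ and $(\iota,f\iota)$ are equivalent. If $f\iota$ is invertible, the automorphism $t\mapsto1/t$ of $P_0=\PP^M\times\PP^1$ shows that they are also equivalent to $(\iota,1/f\iota)$.

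Now let $\iota$ and $\iota'$ be arbitrary. By (a) we may assume that their targets are projective spaces. After stratifying $A$, we may assume that they are closed immersions into principal open subsets $\{f\ne0\}\subset\A^M$ and $\{f'\ne0\}\subset\A^N$ of standard charts. They are then equivalent to
$$\kappa=(\iota,1/f\iota)\qquad\text{and}\qquad\kappa'=(\iota',1/f'\iota'),$$
which are closed immersions into affine spaces. Each coordinate of $\kappa'$ is thus a polynomial in $\kappa$, and conversely. Hence $\kappa$ is equivalent to $(\kappa,\kappa')$ and $\kappa'$ to $(\kappa',\kappa)$. These differ by a permutation of coordinates.
\end{proof}

Let $A\subset X$ be constructible and let $\sigma$ be a permutation of $r$ letters. We write $\sigma_A$ for the piecewise automorphism of the disjoint union of $r$ copies of $X$ which permutes the copies of $A$ by $\sigma$ and fixes everything else.

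\begin{step}\label{boolean}
If $A\subset\PP^M$ is constructible and $\sigma$ is even, then $\sigma_A$ is factorizable.
\end{step}

\begin{proof}
Call a constructible subset $A$ of a smooth projective variety $X$ \emph{good} if $\sigma_A$ is factorizable for all even $\sigma$. It suffices to test this for $r\ge5$. Conjugating on all copies at once shows that goodness depends only on the equivalence class of the embedding. As $X$ itself is good, (a) shows that every smooth closed subvariety is good. Furthermore
$$\sigma_{X-A}=\sigma_X\sigma_A^{-1},\qquad[\sigma_A,\tau_B]=[\sigma,\tau]_{A\cap B}.$$
Since the alternating group on $r\ge5$ letters is perfect, the good subsets of $X$ form a Boolean algebra. (This use of commutators is standard for topological full groups; compare~\cite{Nek}.)

The zero set of a form $f$ of degree $d$ on $\PP^M$ is the intersection of two smooth subvarieties of $P_d$, namely the sections $0$ and $f$. So it is good in $P_d$, and by (a) it is good in $\PP^M$. These zero sets generate the Boolean algebra of constructible sets.
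\end{proof}

Given embeddings $\iota_1,\iota_2,\iota_3:A\to X$ with disjoint images, we call \emph{three-cycle} the piecewise automorphism of $X$ which sends $\iota_j(a)$ to $\iota_{j+1}(a)$, with $j$ taken modulo $3$, and fixes the rest.

\begin{step}\label{cycle}
Every three-cycle on a smooth projective variety is factorizable.
\end{step}

\begin{proof}
A three-cycle is the product of the three-cycles of the strata of any stratification of $A$. By Step~\ref{equiv} we may therefore assume that all $\iota_j$ are equivalent to one embedding $\alpha:A\to\PP^M$. Add two copies of $\PP^M$ to $X$, with copies $\iota_4$ and $\iota_5$ of $\alpha$. The symmetric group on five letters acts by permuting the five copies of $A$.

For $j\le3$ the cycle $(j\,4\,5)$ is, after adding identity summands, conjugate by a morphism of $\cG^{\bl}$ to a three-cycle as in Step~\ref{boolean}. So it is factorizable. These three cycles generate the alternating group, which contains $(1\,2\,3)$.
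\end{proof}

\begin{step}
Commutators are factorizable.
\end{step}

\begin{proof}
This is now Whitehead's lemma. Let $\phi$ and $\psi$ be piecewise automorphisms of $X$, and let $c$ permute three copies of $X$ cyclically. The conjugate $c'$ of $c$ by $\phi\sqcup\id\sqcup\id$ is a three-cycle, and $c'c^{-1}=\phi\sqcup\phi^{-1}\sqcup\id$. So this map is factorizable, and so is $\psi\sqcup\id\sqcup\psi^{-1}$. Their commutator is $[\phi,\psi]\sqcup\id\sqcup\id$.
\end{proof}

\begin{step}
Under (R) and (F), every piecewise isomorphism $\phi$ between smooth projective varieties is factorizable.
\end{step}

\begin{proof}
We use induction on the dimension $n$, starting from the empty variety. The map $\phi$ induces a birational map between the unions of the $n$-dimensional components. Factor its inverse by (F), add components of dimension less than $n$, and compose $\phi$ with the corresponding moves. This reduces us to a map
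$$\phi:T\sqcup A\to T\sqcup B$$
which is the identity on $T-Z$. Here $T$ has pure dimension $n$, the varieties $A$ and $B$ are smooth and projective, and $A$, $B$ and $Z\subset T$ have dimension less than $n$.

By (R), $Z$ embeds in a smooth projective variety $W$ of dimension less than $n$. Let $c$ be the three-cycle of the three copies of $Z$ in $T\sqcup W\sqcup W$. Then
$$(c\sqcup\id_B)\circ(\phi\sqcup\id_{W\sqcup W})\circ(c^{-1}\sqcup\id_A)=\id_T\sqcup\phi',$$
where $\phi':A\sqcup W\sqcup W\to B\sqcup W\sqcup W$. Now $\phi'$ is factorizable by induction and $c$ is factorizable by Step~\ref{cycle}.
\end{proof}

The proof of Proposition~\ref{fact} is complete.

\section{Gluing smooth projective varieties}
From now on we assume (R). Let $\cS$ be the category of connected smooth projective varieties. A \emph{blow-up square} is the square formed by $E$, $\Bl_YX$, $Y$ and $X$, where $Y\subsetneq X$ is a closed immersion in $\cS$.

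By (R), the smooth projective models of a field $K$ form a nonempty directed system. The \emph{stalk} $F_K$ of a presheaf $F$ on $\cS$ is the colimit of its values on these models. Every projective variety $V$ defines a presheaf, again written $V$, with stalks $V(K)$.

Stalks preserve colimits and finite limits. Hence there is a topology on $\cS$ whose sheafification inverts exactly the maps which are bijective on all stalks~\cite[VII.4]{MM}. The word \emph{sheaf} refers to this topology. The following lemma is an elementary case of the descent criteria in~\cite{GN} and~\cite{Kui}.

\begin{lem}\label{descent}
Assume \textup{(D)}. A presheaf of sets is a sheaf if and only if it takes blow-up squares to cartesian squares.
\end{lem}

\begin{proof}
A blow-up square is a pushout on stalks, so sheaves have this property. Conversely, let $F$ have the property and let $F\to G$ be its sheafification. Suppose that this map is bijective on varieties of dimension less than $n$, and let $\dim X=n$. Then $F(X)=G(X)\times_{G(X')}F(X')$ if $X'\to X$ is a blow-up with smooth center, and hence also if it is a composite of such blow-ups. By (D) every model is dominated by such an $X'$. As $F\to G$ is bijective on stalks, $F(X)\to G(X)$ is bijective.
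\end{proof}

\begin{defi}
A monomorphism of sheaves $A\to F$ is a \emph{cofibration} if a section of $F$ lies in $A$ whenever its pull-back along some surjective morphism of $\cS$ does. Let $\cW$ be the smallest full subcategory of pointed sheaves which contains the zero object and the sheaves $X_+=X\sqcup\Spec k$ for $X\in\cS$, and is closed under pushouts along cofibrations.
\end{defi}

\begin{thm}\label{glue}
With these cofibrations, and with isomorphisms as weak equivalences, $\cW$ is a Waldhausen category. There is an equivalence $\K(\cW)\to\K(\Var)$ sending $[X_+]$ to $[X]$.
\end{thm}

Under (D), and so in characteristic zero, the category $\cW$ is defined from $\cS$ and its blow-up squares alone, by Lemma~\ref{descent}.

For the proof let $\Con_*$ be the Waldhausen category of pointed objects of $\Con$, whose cofibrations are the embeddings and whose weak equivalences are the isomorphisms. Cofibrations have canonical complements, so $iS_\bullet\Con_*$ is the bar construction of $\cG$. Thus $\K(\Con_*)=\K(\Var)$.

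Let $\widehat{\Con}$ be the category of presheaves on $\Con$ which take finite disjoint unions to products. Their stalks are the colimits over all integral varieties with function field $K$. The reflection into $\widehat{\Con}$ is a colimit over finite partitions and does not change stalks, so stalks preserve colimits. By noetherian induction they detect isomorphisms.

Let $\rho$ be the colimit-preserving functor from presheaves on $\cS$ to $\widehat{\Con}$ which extends $\cS\to\Con$. It preserves stalks, because it does so on representable presheaves. In particular it factors through sheafification, and $\rho V=V$ for projective $V$.

If $\rho F$ is a variety, we speak of its points and constructible subsets as those of $F$. A map $V\to F$ from a projective variety then induces a piecewise morphism, and we call its image a \emph{closed} subset of $F$. We call a sheaf $F$ \emph{finite} if
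\begin{itemize}
\item $\rho F$ is a variety and the set of all its points is closed, and
\item any two maps from a projective variety $V$ to $F$ agree on a closed subset of $V$.
\end{itemize}

\setcounter{step}{0}
\begin{step}\label{closed}
Let $F$ be finite.
\begin{itemize}
\item[(i)] A subset is closed if and only if its preimage under every map $V\to F$ from a projective variety is closed.
\item[(ii)] Every constructible subset lies in a closed subset of the same dimension.
\item[(iii)] For closed $C$, the sections with image in $C$ form a finite sheaf $F_C$ with $\rho F_C=C$. The cofibrations from finite sheaves to $F$ are, up to isomorphism, the inclusions $F_C\to F$.
\end{itemize}
\end{step}

\begin{proof}
Let $C$ be the image of $V'\to F$. Its preimage in $V$ is the projection of the closed subset of $V\times V'$ on which the two maps agree, so it is closed. For the converse in (i), use a surjective map $V\to F$.

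A point of $F$ with residue field $K$ is an element of $F_K$, so it extends to a map from a model of $K$. Applying this to generic points gives (ii) by noetherian induction.

By (i), a section lies in $F_C$ as soon as its generic point maps to $C$. Hence $F_C$ is a sheaf with stalks $C(K)$, it is finite, and its inclusion is a cofibration. Conversely, let $A\to F$ be a cofibration with $A$ finite. Its image $C$ is closed. Extend a point $c\in C$ to a section $s\in F(X)$ on a model of $k(c)$, and extend a point of $A$ above $c$ to a section $s'\in A(X')$. After passing to a higher model, $X'$ maps onto $X$ and $s'$ is the pull-back of $s$. So $s\in A(X)$. It follows that $A\to F_C$ is bijective on stalks.
\end{proof}

For pointed sheaves we require closed subsets to contain the base point, and we ignore this point when measuring dimension. We identify $C$ with $F_C$.

\begin{step}\label{cell}
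Let $F_1\subset\dots\subset F_m=F$ be closed subsets of a pointed finite sheaf of dimension at most $n$. Let $X$ be a disjoint union of models of the $n$-dimensional generic points of $F$, so high that these points extend to a map $f:X_+\to F$. Let $X_j\subset X$ be the union of the components belonging to $F_j$. Then every sufficiently large nowhere dense closed subset $E\subset X$ is the preimage of a closed subset $Z\subset F$ of dimension less than $n$, such that $f$ induces piecewise isomorphisms $X_j-E\to F_j-Z$ for all $j$.
\end{step}

\begin{proof}
There is a dense open subset $U\subset X$ on which $f$ is an embedding and such that $U\cap f^{-1}F_j=U\cap X_j$ for all $j$. By (ii), choose a closed subset $Z_0$ of dimension less than $n$ containing $F-f(U)$ and $f(X-U)$. Its preimage in $X$ is closed and nowhere dense. For any $E$ containing this preimage, take $Z=Z_0\cup f(E)$.
\end{proof}

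\begin{step}
The objects of $\cW$ are exactly the pointed finite sheaves.
\end{step}

\begin{proof}
To check that two maps from $V$ agree on a closed subset, we may replace $V$ by arbitrarily high models of its irreducible components. This shows that the sheaf associated with a projective variety is finite.

Let $F=B\cup_AD$, where $A$, $B$ and $D$ are finite and $A\subset B$ is closed. Then $\rho F=(\rho B-\rho A)\sqcup\rho D$, and the set of all points of $F$ is closed. Given two maps $V\to F$, we may assume that each factors through $B$ or through $D$. If both factor through $B$, they agree where they agree in $B$, and where both land in $A$ and agree in $D$. Both loci are closed by (i). The other cases are similar and simpler. So $F$ is finite, and $D\to F$ is a cofibration by (iii). Hence all objects of $\cW$ are finite.

Conversely, let $F$ be pointed and finite of dimension $n$. Step~\ref{cell} gives $F=Z\cup_{E_+}X_+$, as one checks on stalks. By induction on $n$, the sheaves $Z$ and $E_+$ belong to $\cW$, and so does $F$.
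\end{proof}

Thus $\cW$ is a Waldhausen category and $\rho:\cW\to\Con_*$ is exact.

\begin{step}
The map $\K(\rho)$ is an equivalence.
\end{step}

\begin{proof}
As in~\cite{Zak} we filter by dimension. Let $\cC$ be the subcategory of objects of dimension at most $n$ in either $\cW$ or $\Con_*$, and let $\cC'$ be the subcategory of objects of dimension less than $n$. K-theory commutes with the union over $n$. So we may assume that $\rho$ is a K-equivalence on $\cC'$, and we must prove that it is one on $\cC$.

We use the mirror image of the relative construction in~\cite[1.5]{Wal}. Let $E_r\subset S_{r+1}\cC$ consist of the flags $Z_1\subset\dots\subset Z_r\subset F$ with all $Z_i$ in $\cC'$. The simplicial operators which fix the last vertex make $E_\bullet$ a simplicial Waldhausen category. Apply the additivity theorem~\cite[1.4]{Wal} to
$$(Z_\bullet\subset Z_r)\rightarrowtail(Z_\bullet\subset F)\twoheadrightarrow(*\subset F/Z_r).$$
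It shows that $\K(\cC)\to\K(E_r)\to\K(S_r\cC')$ is a cofiber sequence, and that $\K(S_r\cC')\simeq\K(\cC')^r$. After realizing in $r$, it therefore suffices to show that $\rho$ is an equivalence on $|\K(E_\bullet)|$. For this it suffices that it is an equivalence on $|[r]\mapsto iS_mE_r|$ for each $m$.

In a cofibration of $E_r$, the flag of the source is the intersection of the source with the flag of the target. Intersections of closed subsets are closed by (i). So an object of $S_mE_r$ amounts to two flags $F_1\subset\dots\subset F_m$ and $Z_1\subset\dots\subset Z_r\subset F_m$.

Let $\cQ$ be the category whose objects are flags $F_\bullet$ of length $m$, and whose morphisms are the maps isomorphic to projections $F_\bullet\to F_\bullet/(F_\bullet\cap Z)$ with $Z\subset F_m$ in $\cC'$. These are closed under composition by (i). Then $iS_mE_r$ is equivalent to the groupoid of chains of $r$ morphisms in $\cQ$, and the realization in question is $B\cQ$.

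Taking $n$-dimensional generic points gives a functor from $\cQ$ to the groupoid of flags of finite families of fields of transcendence degree $n$. It commutes with $\rho$. We claim that its comma categories are filtered. Quillen's Theorem~A then shows that it is a weak equivalence, which finishes the proof.

The comma categories are nonempty by (R). Suppose that the generic points of two flags have been identified. Apply Step~\ref{cell} to both, with the same $X$ and $E$. Then both flags project onto $X_{\bullet+}/(X_\bullet\cap E)_+$. Finally, two parallel morphisms which agree on generic points agree outside a constructible set of dimension less than $n$. By (ii), both images of this set lie in some $Z\in\cC'$, and the morphisms become equal after dividing by $Z$. The same arguments apply to $\Con_*$, where every constructible subset is a subobject.
\end{proof}

\section{Complexes of smooth projective varieties}
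By a \emph{complex} we mean a bounded complex whose terms are finite formal sums of objects of $\cS$, and whose differentials are matrices of $\Z$-linear combinations of morphisms. It is \emph{exact} if, for every $K$, the complex of free abelian groups on its $K$-points is exact. An example is the \emph{blow-up complex} $E\to\Bl_YX\oplus Y\to X$.

\begin{thm}\label{complexes}
Assume \textup{(R)}. Then $\K_0(\Var)$ is the free abelian group on the isomorphism classes of $\cS$, modulo the relations $\sum(-1)^i[C_i]=0$ for exact complexes $C$. If \textup{(D)} holds as well, the exact complexes are, up to homotopy, the direct summands of iterated cones of shifted blow-up complexes.
\end{thm}

We prepare the proof with coefficients $\Lambda$, either $\Z$ or the sphere spectrum $\Sph$. Let $\cP$ be the stable $\infty$-category of presheaves of $\Lambda$-modules on $\cS$, and let $\cN$ consist of those whose stalks vanish. Let $\cF_n$ be the stable subcategory generated by the $\Lambda[X]$ with $X\in\cS$ and $\dim X\le n$. Put
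$$\cF=\bigcup\cF_n,\qquad\cB_\Lambda=\cF/(\cF\cap\cN).$$
For $\Lambda=\Z$, the objects of $\cF$ are the complexes and those of $\cF\cap\cN$ are the exact ones. A map with cofiber in $\cN$ is called a \emph{local equivalence}.

\begin{lem}\label{linear}
The functor $\cB_\Lambda\to\cP/\cN$ is fully faithful. Under \textup{(D)}, the category $\cF\cap\cN$ is the thick subcategory of $\cF$ generated by the total cofibers of blow-up squares.
\end{lem}

\begin{proof}
We prove two statements by induction on $n$. Both are trivial for $n=-1$.
\begin{itemize}
\item[$(1_n)$] Every map $P\to N$ with $P\in\cF_n$ and $N\in\cN$ factors through an object of $\cF_n\cap\cN$.
\item[$(2_n)$] The class $\cT_n$ of objects which receive a local equivalence from an object of $\cF_n$ is stable, and it contains $\Lambda[V]$ for all projective $V$ of dimension at most $n$.
\end{itemize}
The first statement, for all $n$, implies full faithfulness by Verdier's criterion~\cite[Section~10]{Kel}.

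The objects $P$ satisfying $(1_n)$ are closed under shifts. They are also closed under extensions $P'\to P\to P''$. Indeed, factor $P'\to N$ through $R'$, and then factor $P''\to\cofib(R'\to N)$ through $R''$. The pull-back of $R''$ to $N$ is an extension of $R''$ by $R'$, and $P\to N$ factors through it.

So let $P=\Lambda[X]$ with $\dim X=n$. The map to $N$ vanishes on some higher model $X'$, so it factors through $C=\cofib(\Lambda[X']\to\Lambda[X])$. Let $Z\subset X$ be a nowhere dense closed subset outside which $X'\to X$ is an isomorphism, and let $E$ be its preimage. Then $\cofib(\Lambda[E]\to\Lambda[Z])\to C$ is a local equivalence. By $(2_{n-1})$ there is thus a local equivalence $Q\to C$ with $Q\in\cF_{n-1}$. By $(1_{n-1})$ the composite $Q\to N$ factors through some $R\in\cF_{n-1}\cap\cN$. Then $C\to N$ factors through the pushout $C\cup_QR$, which lies in $\cF_n\cap\cN$. This proves $(1_n)$.

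By $(1_n)$, a map from an object of $\cF_n$ lifts along any local equivalence, after precomposition with a local equivalence in $\cF_n$. Hence $\cT_n$ is closed under cofibers. For $V$ of dimension $n$, resolving the $n$-dimensional components gives a local equivalence
$$\cofib(\Lambda[E]\to\Lambda[X]\oplus\Lambda[Z])\to\Lambda[V]$$
with $X$ smooth and with $E$ and $Z$ of smaller dimension. This proves $(2_n)$.

Now assume (D), and let $N\in\cN$ take blow-up squares to cartesian squares. If $N$ vanishes in dimensions less than $n$, it inverts blow-ups in dimension $n$. By (D) it then vanishes in dimension $n$. So $N=0$. It follows that the total cofibers of blow-up squares generate $\cN$ as a localizing subcategory. By~\cite{Nee} they generate its compact objects as a thick subcategory.
\end{proof}

Send $F\in\cW$ to the presheaf of reduced free $\Lambda$-modules on $F$, viewed in $\cP/\cN$. This takes pushouts along cofibrations to pushouts, as one sees on stalks. By Lemma~\ref{linear} and the definition of $\cW$, we obtain an exact functor $M:\cW\to\cB_\Lambda$.

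\begin{proof}[Proof of Theorem~\ref{complexes}]
The last assertion is contained in Lemma~\ref{linear}. Let $G$ be the group defined by the stated generators and relations. Then $G=\K_0(\cB_\Z)$, since the Euler characteristic in $G$ is additive on cones and vanishes on exact complexes. By Theorem~\ref{glue}, the functor $M$ gives a homomorphism $\K_0(\Var)\to G$ with $[X]\mapsto[X]$. Both groups are generated by these classes. It remains to show that an exact complex $C$ has Euler characteristic zero in $\K_0(\Var)$.

Consider rules $u$ which assign to each point $v$ of a variety $V$ an element of $\Z[V'(k(v))]$, and which are finite linear combinations of piecewise morphisms to $V'$ defined on constructible subsets of $V$. They are the morphisms of an additive category. For $V'=V$, the coefficient of $v$ in $u(v)$ is a constructible function on $V$. Let $\tau(u)\in\K_0(\Var)$ be its integral. Then $\tau$ is additive and $\tau(\id_V)=[V]$. For partially defined piecewise morphisms $f$ and $g$, the fixed loci of $fg$ and $gf$ are isomorphic. Hence $\tau(uu')=\tau(u'u)$ in general.

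In this category $C$ is contractible. To see this, construct $h_i:C_i\to C_{i+1}$ by induction on $i$. At each point the value of $\id-h_{i-1}d$ is a cycle, and hence a boundary. A lift at a generic point extends to an open subset, and noetherian induction gives $h_i$ with $dh_i+h_{i-1}d=\id$. Therefore
$$\sum(-1)^i[C_i]=\sum(-1)^i\bigl(\tau(dh_i)+\tau(h_{i-1}d)\bigr)=0.\qedhere$$
\end{proof}

\section{The universal cohomology theory}
Put $\cB=\cB_\Sph$. Under (D), Lemma~\ref{linear} says that $\cB$ is the stable $\infty$-category freely generated by $\cS$, subject to blow-up squares being cocartesian. Every functor from $\cS$ to a small stable $\infty$-category $\cC$ which makes these squares cocartesian therefore induces a map
$$\K(\Var)\simeq\K(\cW)\to\K(\cB)\to\K(\cC).$$

\begin{thm}\label{split}
Assume \textup{(R)}. The map $\K(\Var)\to\K(\cB)$ is the inclusion of a direct summand, and it is bijective on $\pi_0$.
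\end{thm}

Our model is Waldhausen's splitting of stable homotopy off the algebraic K-theory of spaces by means of a trace. We use two known facts.

First, let $\Span$ be the $(2,1)$-category of spans in $\Con$, and let $\cM$ be the category of product-preserving functors from $\Span^{\mathrm{op}}$ to spectra. It is stable and symmetric monoidal. There is a symmetric monoidal functor $y:\Span\to\cM$ which preserves finite sums, and the endomorphism spectrum of the unit of $\cM$ is the group completion of the endomorphism groupoid of $\Spec k$ in $\Span$; see~\cite{Bar,BGS}. This groupoid is $\cG$, so the spectrum is $\K(\Var)$.

Second, let $\mathcal D$ be a small stable symmetric monoidal $\infty$-category in which all objects are dualizable. There is a natural map of spectra $\chi$ from $\K(\mathcal D)$, through $\operatorname{THH}(\mathcal D)$, to the endomorphism spectrum of the unit. On the space of objects of $\mathcal D$ it is the categorical dimension, that is, the trace of the identity; see~\cite{HSS,Ram}.

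\begin{proof}[Proof of Theorem~\ref{split}]
Every object $V$ of $\Span$ is self-dual by means of its diagonal. Its dimension is $V\times_{V\times V}V=V$, naturally for piecewise isomorphisms. Let $\mathcal D\subset\cM$ be the stable subcategory of dualizable objects. The functor $j:\Con_*\to\mathcal D$ given by $j(V)=\cofib(y(*)\to y(V))$ is exact, and $j(V_+)=y(V)$. So the composite
$$\theta:\K(\Var)=\K(\Con_*)\xrightarrow{\K(j)}\K(\mathcal D)\xrightarrow{\ \chi\ }\K(\Var)$$
restricts on $B\cG$ to the group completion map. The Pontryagin ring of $\Omega^\infty\K(\Var)$ is the localization of $H_*(B\cG)$ at $\pi_0$. Hence $\Omega^\infty\theta$ is a homology equivalence of grouplike H-spaces, and $\theta$ is an equivalence.

Consider the colimit-preserving functor $\cP\to\cM$ which sends $\Sph[X]$ to $y(X)$. As $y$ preserves finite sums, it factors through the spectrum-valued version of $\widehat{\Con}$. The first factor is the spectrum-valued version of $\rho$. It preserves stalks, and stalks detect equivalences in its target, for the same reasons as before. So our functor kills $\cN$ and induces an exact functor $\Phi:\cB\to\mathcal D$.

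For $F\in\cW$, the natural map from $\rho(\Sigma^\infty F)$ to the object represented by the pointed variety $\rho F$ is an equivalence on stalks. Thus $\Phi M\simeq j\rho$, and
$$\chi\circ\K(\Phi)\circ\K(M)\simeq\theta\circ\K(\rho).$$
The right-hand side is an equivalence by Theorem~\ref{glue}, so $\K(M)$ has a left inverse. Finally, $\K_0(M)$ is surjective because $\cB$ is generated by $\cS$.
\end{proof}

\begin{rem}
Under (D) the complementary summand is not zero, so Theorem~\ref{split} cannot be improved to an equivalence. The constant functor on $\cS$ with value $\Sph$ makes blow-up squares cocartesian. It therefore splits the map $\K(\Sph)\to\K(\cB)$ given by $\Spec k$. By naturality of $\chi$, the retraction $\K(\cB)\to\K(\Var)$ restricted to $\K(\Sph)$ factors through $\Sph$. But $\pi_5\Sph=0$, whereas $\K_5(\Sph)\otimes\mathbb Q=\K_5(\Z)\otimes\mathbb Q\ne0$ by the theorems of Waldhausen and Borel.
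\end{rem}

\end{document}
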